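\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newtheorem{mainthm}{\sc Theorem}
\newtheorem*{cor*}{\sc Corollary}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{defn}[thm]{\sc Definition}
\numberwithin{equation}{section}

\title{Smale transversality in families of gradient flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a family of gradient vector fields on a closed manifold, depending on any number of parameters, can be uniformly approximated by a family that has only Morse and birth-death zeros and whose stable and unstable manifolds are transverse for \emph{every} value of the parameter. The same holds on any smooth bundle of closed manifolds. Thus handle slides, and all other tangencies, can be removed from parametrized Morse theory. A relative version shows that the space of framed functions remains contractible when the Smale condition is imposed on their gradients.
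\end{abstract}

\section*{Introduction}

\paragraph{The setting.} Let $\pi:E\to B$ be a smooth bundle whose fibre is a closed $n$-manifold $M$ and whose base is a compact $d$-manifold. A \emph{gradient family} is a vertical vector field $X=-\nabla f$, where $f:E\to\R$ is smooth and the gradient refers to some smooth fibrewise metric. Its restriction to the fibre over $b$ is denoted by $X_b$. The \emph{index} of a zero is the number of positive eigenvalues of the linearization. A zero is a \emph{birth-death point} if the Hessian of $f$ has a one-dimensional kernel, on which the third derivative of $f$ does not vanish. The family is \emph{generalized Morse} if each zero is either non-degenerate or a birth-death point.

The stable set of a birth-death point is a half-space, bounded by the strong stable manifold. We call its boundary and its interior \emph{stable strata}. If the index is $k$, they have codimension $k+1$ and $k$ in the fibre. The stable manifold of a non-degenerate zero counts as one stratum. Unstable strata are defined likewise. A \emph{tangency} is a non-constant orbit along which an unstable and a stable stratum are not transverse. The simplest example is a \emph{handle slide}, an orbit joining two non-degenerate zeros of the same index. A generalized Morse family is \emph{generalized Morse-Smale} if no $X_b$ has a tangency.

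\paragraph{The main result.} A single gradient can be freed from tangencies by a small perturbation. In a generic family, tangencies occur over a hypersurface of $B$, and general position cannot remove them. We show that they can all be traded for births and deaths.

\begin{mainthm}\label{main1}
Let $X$ be any gradient family on $\pi:E\to B$ and let $U$ be a neighborhood of its zero set. Then $X$ is a uniform limit of generalized Morse-Smale families which agree with $X$ outside $U$. In particular, every smooth bundle of closed manifolds over a compact manifold carries a generalized Morse-Smale family.
\end{mainthm}

There is no restriction on $n$, on $d$, or on the topology of the bundle. Generalized Morse-Smale families form a $C^2$-open set of gradient families, by Corollary \ref{open} below. The theorem is optimal in two respects. The approximation cannot be made in $C^1$, since a saddle connection on a surface that is crossed with non-zero speed survives $C^1$-small changes of the family. Birth-death points cannot be dispensed with either: without them, the monodromy along a loop in $B$ would permute the unstable cells, and so would have finite order in homology.

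Abbondandolo and Majer \cite{AM} proved that every Morse-Smale gradient-like flow decomposes $M$ into a CW-complex. Their theorem and ours give a picture of how such decompositions can be arranged in a bundle.

\begin{cor*}
For every bundle $\pi:E\to B$ as above there are a gradient family $X$ and an immersed hypersurface $\Delta\subset B$ with normal crossings, with the following properties. For $b\notin\Delta$ the unstable manifolds of $X_b$ form a CW-decomposition of the fibre. Up to homeomorphism, it depends only on the component of $B\setminus\Delta$ containing $b$. Across a sheet of $\Delta$, the only bifurcation is the birth of one pair of cells of consecutive dimensions.
\end{cor*}

A \emph{framing}, in the sense of Igusa, is a trivialization of the unstable spaces at the zeros which is compatible with births and deaths, see Definition \ref{framing}. We shall prove Theorem \ref{main1} in the following relative form.

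\begin{mainthm}\label{main2}
In Theorem \ref{main1}, assume that $X$ is generalized Morse-Smale and framed over a neighborhood of a closed, possibly empty, set $A\subset B$. Then the approximating families can be chosen to be framed and to agree with $X$, framing included, over a neighborhood of $A$.
\end{mainthm}

Taking for $B$ a disk and for $A$ its boundary, we obtain that \emph{the space of framed generalized Morse-Smale gradients on $M$ is contractible}, in the sense that every smooth family over a sphere extends to the disk. Likewise, on any bundle two framed generalized Morse-Smale families are homotopic through families of the same kind.

\paragraph{Some history.} The transversality theorem for a single gradient is due to Smale \cite{Sm}. For one parameter, Newhouse and Peixoto \cite{NP} joined any two Morse-Smale flows by an arc with finitely many bifurcations, and the tangencies in such arcs can be replaced by saddle-nodes, see Newhouse \cite{Ne} and Fleitas \cite{Fl}. These are the closest predecessors of Theorem \ref{main1}. We do not know of a result of this kind for two or more parameters.

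In differential topology, families of functions have been studied since the work of Cerf \cite{Ce} and of Hatcher and Wagoner \cite{HW}, where handle slides are a basic ingredient. Igusa \cite{Ig1,Ig2} showed, in a range of dimensions, that singularities worse than birth-death points can be avoided and that the space of framed functions is highly connected. The contractibility of this space was proved by Lurie \cite{Lu} and by Eliashberg and Mishachev \cite{EM}. These theorems remove local degeneracies and say nothing about connecting orbits. Theorem \ref{main2} removes the global degeneracies as well. The theorem of \cite{EM} is the one deep result that we use. Fibrewise transversality has also been used as a hypothesis, notably in the work of Bismut and Goette on higher torsion \cite{BG}.

In dynamics, Palis and Takens \cite{PT} and Dias Carneiro and Palis \cite{DP} proved that generic families of gradients with one or two parameters are structurally stable. Takens \cite{Ta} showed that saddle connections create moduli when there are many parameters. Our families have no such connections, but we do not address their structural stability here.

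\paragraph{A proof based on families on the line.} We argue by descending induction on the codimension $j$ of the stable strata. By Sard's theorem, most parallel copies of a stable manifold are free of tangencies, but no copy stays so for all parameters. We therefore replace a zero of index $j$ by a chain of zeros of index $j$ and $j-1$, arranged on a short arc in one of its unstable directions. The zeros of index $j$ sit at good positions and die before these positions become bad. The remaining tangencies end at zeros of index $j-1$ and are left to the next step. The required families on the arc are constructed in Section \ref{linesec}.

The main difficulty comes from the birth-death points of index $j$, whose stable sets have to be subdivided too. The product of an old birth with a new one is a hyperbolic umbilic, which is not allowed. In Section \ref{planesec} we resolve it by a planar model in which the two directions are coupled with a carefully chosen sign. The model is piecewise cooperative, and this keeps the relevant separatrices at good positions. The link between cooperativity and transversality is well known, see \cite{FO}. Sections \ref{tubesec} and \ref{removesec} insert these models into the given family, going down from the highest critical values.

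\section{Gradient families and framings}\label{gradsec}

A gradient family over a manifold with boundary extends to the double, so we assume that $B$ is closed. For a generalized Morse family, $\Sigma$ denotes the zero set and $\Gamma_k$ the set of birth-death points of index $k$. We write $\Sigma^k$ for the closed set of zeros having at least $k$ non-negative eigenvalues. Thus $\Sigma^{k+1}$ consists of $\Gamma_k$ and of the zeros of index greater than $k$.

\begin{defn}\label{framing}
A framing consists of continuous vertical vector fields $e_k$ along $\Sigma^k$, for $1\le k\le n$, with the following properties. At a zero of index $i$, the vectors $e_1,\dots,e_i$ are a basis of the unstable space. At a point of $\Gamma_i$, the vector $e_{i+1}$ spans the kernel and points to the side from which orbits arrive, that is, $d^3f(e_{i+1},e_{i+1},e_{i+1})>0$.
\end{defn}

A framing can be deformed into a smooth orthonormal one. By projecting onto spectral subspaces, it can be carried over to $C^2$-close families, and hence along a path of metrics. We make such adjustments without comment. They are never needed near $A$.

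\begin{thm}[{\cite[Extension theorem]{EM}}]\label{EMthm}
Let $W$ be a foliated manifold and $F\subset W$ a closed set. Let a function be given near $F$ whose restrictions to the leaves have only Morse and birth-death critical points, together with a framing. Then there is a framed function of the same kind on $W$ which agrees with the given one near $F$.
\end{thm}

The next lemma allows us to modify vector fields instead of functions.

\begin{lem}\label{isgrad}
Let $X$ be a generalized Morse family and let $N_1,\dots,N_l$ be open sets covering $\Sigma$. Let $X'$ be a vertical vector field which has finitely many zeros in each fibre and is a gradient on each $N_i$. If $X'$ is $C^0$-close enough to $X$, then it is a gradient family.
\end{lem}

\begin{proof}
Every internally chain transitive compact set of $X'_b$ lies in some $N_i$. Otherwise a Hausdorff limit would give such a set for $X$ which is not a point. Hence the chain recurrent points of $X'_b$ are its zeros, and there is a smooth function $\ell$ with $d\ell(X'_b)<0$ away from them \cite{Co,FP}.

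Let $\phi^t$ be the flow of $X_b'$. Given a non-stationary point $p$, choose $t$ so that $\ell(\phi^t(p))$ is not the value of $\ell$ at a zero, and compose $\ell\circ\phi^t$ with a smooth step function. We get a function which is constant near each zero, does not increase along the flow, and has negative derivative at $p$. Now take a function on $E$ which is a local potential of $X'$ near each zero of $X'_b$, and add large multiples of finitely many of these functions. The result is, over a neighborhood of $b$, a potential near the zeros and has negative derivative along $X'$ elsewhere. So it is a potential for some metric. The relation between $X'$, the potential and the metric is linear in the last two, and a partition of unity on $B$ concludes the proof.
\end{proof}

\section{Limits of tangencies}\label{limitsec}

Let $X$ be a generalized Morse gradient on $M$. At a non-stationary point, let $N^s$ and $N^u$ be the conormal spaces of the stable and of the unstable stratum. Tangencies are the orbits on which $N^s\cap N^u\neq0$. The tangent space of a stable stratum is spanned by $X$ and by the vectors which decay exponentially. Since the linearized equation is asymptotically autonomous, a covector annihilating $X$ lies in $N^s$ if and only if it does not grow exponentially in forward time. If it does, its direction approaches the expanding subspace at the limit zero. This way of expressing transversality goes back to Ma\~n\'e \cite{Ma}.

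We say that generalized Morse gradients $X^m$ converge \emph{tamely} to $X$ if they converge in $C^0$, they converge in $C^1$ away from the zeros of $X$, and in a chart at each zero $p$
\[
DX^m(x)+G_m(x)H\to0\qquad\text{as } (m,x)\to(\infty,p).
\]
Here $H$ is the Hessian of $f$ at $p$, and the $G_m(x)$ lie in a compact set of positive definite symmetric matrices. Convergence in $C^1$ is tame.

A \emph{broken orbit} is a finite sequence of non-constant orbits, its \emph{pieces}, each starting at the zero where the previous one ends. As usual, orbits $\gamma_m$ of $X^m$ subconverge to a broken orbit or to a single zero of $X$.

\begin{lem}\label{limits}
Assume that $X^m\to X$ tamely.
\begin{enumerate}[(i)]
\item If orbits $\gamma_m$ on stable strata of codimension at least $c$ converge to a broken orbit, then its last piece lies on a stable stratum of codimension at least $c$.
\item Tangencies $\gamma_m$ cannot converge to a single zero. If they converge to a broken orbit, one of its pieces is a tangency.
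\item If covectors $\xi_m\in N^u(X^m)$ converge to a covector $\xi\notin N^u(X)$ at a non-stationary point $x$, then there is a broken orbit whose last piece contains $x$ and one of whose earlier pieces is a tangency.
\end{enumerate}
\end{lem}

\begin{proof}
At a zero $p$ choose coordinates in which $H$ is diagonal with entries $0,\pm1$. Write $\xi=\xi_0+\xi_h$, where $\xi_0$ is the component in the kernel, and set $Q(\xi)=\xi^THξ$. Near $p$, covectors evolve by $\dot\xi=(HG_m+o(1))\xi$. Therefore
\[
\dot\xi_0=o(|\xi|),\qquad \dot Q=2\xi_h^TG_m\xi+o(|\xi|^2)\ge c_1|\xi_h|^2-c_2|\xi_0|^2,
\]
with $c_1>0$. Fix a large $\kappa$ and consider the disjoint cones $K^\pm=\{\pm Q>\kappa|\xi_0|^2\}$. In a neighborhood of $p$ and for large $m$, the cone $K^+$ is forward invariant and its elements grow exponentially. The same is true of $K^-$ in backward time. The eigenspaces of $HG$ are $G$-orthogonal, and $HG\xi=a\xi$ with $a\neq 0$ implies $Q(\xi)=\xi^TG\xi/a$. So the covectors that grow exponentially under $X$ eventually enter $K^+$, and similarly in backward time.

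Let $\xi_m\ne0$ be covectors transported along $\gamma_m$ and annihilating $X^m$. After normalization, they subconverge to a non-zero covector $\xi^i$ along the $i$-th piece. The cones give three facts. If $\xi_m\in N^s$, then the limit on the last piece is in $N^s$. If $\xi_m\in N^u$, then the limit on the first piece is in $N^u$. If $\xi^i\notin N^s$, then $\xi^{i+1}\in N^u$, because $\xi_m$ cannot pass from $K^+$ to $K^-$. The first fact proves (i). By the other two, membership in $N^u$ propagates from piece to piece until a tangency is met. This proves (iii) and the second claim in (ii).

Finally, suppose that tangencies $\gamma_m$ converge to $p$, and take $0\neq\xi_m\in N^s\cap N^u$. Then $\xi_m$ never lies in $K^\pm$. Shift time so that $|\dot\gamma_m|$ is maximal at $0$, and normalize $\dot\gamma_m$ and $\xi_m$ at this time. In the limit we get non-zero solutions of $\dot v=-G(t)Hv$ and $\dot\xi=HG(t)\xi$ on $\R$, with $v$ bounded, $\xi(v)=0$ and $|Q(\xi)|\le\kappa|\xi_0|^2$. The derivative of $v^THv$ is $-2(Hv)^TG\,Hv$. Hence $Hv\to0$ at both ends, and then $Hv\equiv0$. So $v$ spans the kernel, and $\xi_0=0$. It follows that $Q(\xi)\equiv0$, which contradicts $\dot Q>0$.
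\end{proof}

Our induction involves the following conditions:
\begin{enumerate}
\item[$(T_j)$] no tangency lies on a stable stratum of codimension at least $j$;
\item[$(T_j')$] no tangency ends at a point of $\Sigma^{j+1}$.
\end{enumerate}
We have $(T_j)\Rightarrow(T_j')\Rightarrow(T_{j+1})$. Condition $(T_n)$ is empty, and $(T_1)$ says that there are no tangencies. Counting dimensions gives:
\begin{equation}\label{count}
\begin{minipage}{0.85\textwidth}
if the unstable stratum of an orbit is transverse along it to an invariant manifold of codimension at least $j$, then the orbit starts in $\Sigma^{j+1}$.
\end{minipage}
\end{equation}
Assume $(T_j')$, and consider a broken orbit whose last piece is as in (\ref{count}). Going backward, we see that all earlier pieces end in $\Sigma^{j+1}$ and are transverse. Together with Lemma \ref{limits}, this proves the following.

\begin{cor}\label{open}
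Each of the conditions $(T_j)$ and $(T_j')$ is open with respect to tame convergence. If a family satisfies $(T_j')$, the zeros having a tangency on a stable stratum of codimension $j$ form a compact subset of $\Sigma^j\setminus\Sigma^{j+1}$.
\end{cor}

\section{Families on the line}\label{linesec}

Let $C$ be a manifold with a submersion whose fibres are disjoint unions of arcs, which we call \emph{leaves}. Let $v$ be a vector field along the leaves, and let $v'$ be its derivative with respect to arc length. A zero is a \emph{sink} if $v'<0$, a \emph{source} if $v'>0$, and a \emph{fold} if $v'=0\ne v''$. We denote by $\Lambda(v)$ the closed set of zeros which are not sinks. If all zeros are of these three kinds, a framing is a continuous orientation of the leaves along $\Lambda(v)$ which at each fold is opposite to the direction of $v$ nearby.

Near any compact set $v$ is a gradient: primitives exist over small open sets of the base, and can be patched by a partition of unity on the base.

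\begin{lem}\label{EM1}
Let $v$ be a gradient which is framed outside a closed set $D\subset C$, and let $N$ be an open neighborhood of $D$ on which $|v|<\kappa$. Then there is a framed field $\tilde v$ which agrees with $v$, framing included, outside a closed subset of $N$, and which satisfies $|\tilde v|<\kappa$ on $N$.
\end{lem}

\begin{proof}
Apply Theorem \ref{EMthm} to a potential of $v$, taking for $F$ the complement of a smaller neighborhood of $D$. Multiply the resulting field by a positive function which is at most $1$, is small enough on this neighborhood, and equals $1$ near $C\setminus N$.
\end{proof}

\begin{lem}\label{avoid}
Let $v$ be framed, $Z\subset C$ compact, $L$ a compact neighborhood of $\Lambda(v)\cap Z$, and $\kappa>0$. Then there are $\eta>0$ and a neighborhood $Z^+$ of $Z$ with the following property. If $Z'\subset Z^+$ is compact and $Z'\cap L$ contains no arc of a leaf of length $\eta$, then there is a framed field $\tilde v$, equal to $v$ outside $L$, with
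\[
|\tilde v-v|<\kappa,\qquad \Lambda(\tilde v)\cap Z'=\emptyset.
\]
\end{lem}

\begin{proof}
Choose a cut-off function $\chi$ supported in the interior of $L$, and a compact neighborhood $Z^+$ of $Z$, so that $\chi=1$ near $\Lambda(v)\cap Z^+$. Fix $a>\max_L|v'|$.

There is a field $q$ with $|q|\le2\eta$ and $q'=-1$ on $Z'\cap L$. Indeed, in one fibre this set lies in the interior of finitely many disjoint arcs of length less than $2\eta$, and we can take $q$ affine on each of them. The same choice works in nearby fibres, and the conditions on $q$ are convex.

Set $v_1=v+a\chi q$. For small $\eta$, a zero of $v_1$ in $Z'$ is close to a zero of $v$ in $Z^+$. Either $\chi=1$ near it, and then $v_1'=v'-a<0$. Or $v'$ is bounded above there by a fixed negative number, and then $v_1'\le v'+O(\eta)<0$. Thus $D=\Lambda(v_1)\cap\supp\chi$ is disjoint from $Z'$. Outside $D$, the field $v_1$ inherits the framing of $v$. We apply Lemma \ref{EM1} in a small neighborhood of $D$.
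\end{proof}

When $C=P\times\R$, with points $(\sigma,y)$, we call a framed field \emph{normal} if near each fold
\begin{equation}\label{normal}
v=(u^2+\mu(\sigma))\,\partial_u,\qquad u=\pm(y-y_0(\sigma)).
\end{equation}
A framed field with compact fold set can be made normal by a $C^0$-small change in an arbitrarily small neighborhood of the folds. To do so, let $y_0$ be the nearby zero of $v'$. Replace $v$ by its quadratic Taylor polynomial at $y_0$, using a cut-off at the scales $|y-y_0|\sim s$ and $|v(y_0)|\sim s^2$. For small $s$ this change is $C^2$-small along the leaves. Then multiply by a positive function to normalize the leading coefficient. Nothing changes where $v$ is already normal.

\section{A planar model}\label{planesec}

We now combine a birth $\dot z=z^2+\lambda$ with a family $\dot y=v(y)$. A planar birth-death point is called a \emph{saddle-source} if its non-zero eigenvalue is positive, and a \emph{saddle-sink} otherwise. Exactly one non-constant orbit converges to a saddle-source. We call it its \emph{ray}.

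With $k=0$, the system in the next lemma is the classical section of the unfolding of the hyperbolic umbilic, and has one cusp. The term $k$ removes the cusp.

\begin{lem}\label{cusp}
There is a smooth function $k(u,\lambda,\mu)$ with $|k|\le1$, supported in
\[
\mathcal N=\bigl\{0<u<2,\ -\lambda-u>\tfrac1{25},\ |u^2+\mu+\sqrt{-\lambda-u}\,|<\tfrac1{10}\bigr\},
\]
such that the gradient system
\[
\dot z=z^2+\lambda+u,\qquad \dot u=u^2+\mu+z+k(u,\lambda,\mu)
\]
is generalized Morse, and $k$ vanishes near its zeros with $z\le0$. Moreover, there is a continuous sign $s=\pm1$ on the set of sources and saddle-sources, equal to $1$ outside a closed subset of $\mathcal N$, such that the ray of a saddle-source arrives from the side of increasing $su$.
\end{lem}

\begin{proof}
On the curve $z=\sqrt{-\lambda-u}>0$ we have $\dot z=0$ and $\dot u=\varphi+k$, where $\varphi=u^2+\mu+z$. As a function of $u$,
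\[
\varphi'=2u-\frac1{2z},\qquad \varphi''=2-\frac1{4z^3}.
\]
The set $D=\{\varphi=0,\ \varphi'\ge0,\ u\le1\}$ is closed. On it $4uz\ge1$, so $D\subset\mathcal N$. At a degenerate zero of $\varphi$ outside $D$ we have $z=1/(4u)<1/4$, hence $\varphi''<0$. So $\partial_u$ frames $\varphi\,\partial_u$ outside $D$. Lemma \ref{EM1} gives a field $\psi\,\partial_u$, framed by some $s\,\partial_u$, with $|\psi|<1/10$ on $\mathcal N$. We set $k=\psi-\varphi$.

The Jacobian of the system never vanishes. The zeros with $z>0$ correspond to the zeros of $\psi$, with the same multiplicity, and the determinant is $2z\psi'$. So sources and saddle-sources correspond to $\Lambda(\psi)$. At a saddle-source the curve $\dot z=0$ is tangent to the kernel, so the cubic term of the potential can be computed along it. This gives the claim about $s$.

If $\dot z=0$, $z\le0$ and $(u,\lambda,\mu)\in\mathcal N$, then $\dot u=\psi-2|z|<0$. Hence $k$ vanishes near the zeros with $z\le0$. These are roots of $(u^2+\mu)^2+\lambda+u$, with $z=-u^2-\mu$. A triple root satisfies $4uz=1$ and $z=2u^2$, which is impossible for $z\le0$.
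\end{proof}

Fix small numbers $\delta,r>0$ and a function $\lambda$ on a manifold $P$ with $|\lambda|<\delta^2/16$. Let $\zeta(\sigma,y)=\zeta_1(\sigma)\zeta_2(y)$ be a compactly supported cut-off function, with $\zeta_2=1$ for $|y|\le r/2$ and $\zeta_2=0$ for $|y|\ge r$. Let $v$ be a normal framed field on $P\times\R$ which equals $y\,\partial_y$, with framing $\partial_y$, outside a compact subset of the interior of $\{\zeta_1=1,\ |y|\le r/2\}$.

Choose a smooth function $\beta_0(u,\mu)\ge u^2+\mu$ which is non-decreasing in $u$ for $u\ge0$ and satisfies
\[
\beta_0=1\ \text{ if } |u|\le\tfrac12,\ |\mu|\le\tfrac14;\qquad \beta_0=u^2+\mu\ \text{ if } |u|\ge2\text{ or }|\mu|\ge1.
\]
For instance, one can interpolate, by a cut-off in $\mu$, between $u^2+\mu$ and a smoothing from above of $\max(u^2+\mu,1)$.

Let $\eps=\eps(\sigma)$ be a small positive function. In the coordinates (\ref{normal}), we call $\{|u|\le2\eps,\ |\mu|\le\eps^2\}$ a \emph{box} and $\{|u|\le\eps/2,\ |\mu|\le\eps^2/4\}$ its \emph{core}. Define a field $\beta$ by
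\[
\beta=\eps^2\beta_0(u/\eps,\mu/\eps^2)\,\partial_u\ \text{ in the boxes},\qquad \beta=v\ \text{ elsewhere}.
\]
Identifying fields with their $\partial_y$-components, set $\alpha=\eps\zeta\int_0^y\beta\,dy$. In a core we have $\lambda+\alpha=\tilde\lambda(\sigma)+\eps^3u$, and there we put
\[
k_\eps=\eps^6k(u/\eps^3,\tilde\lambda/\eps^6,\mu/\eps^6)\,\partial_u .
\]
On its support $u$ and $\mu$ are $O(\eps^3)$, so $k_\eps$ extends by zero outside the cores. Finally, let $\varpi(z)$ be a cut-off function which is $0$ for $z\le-\delta$ and $1$ for $z\ge-\delta/2$. Our model is the following system on $\{|z|\le1\}$:
\begin{equation}\label{model}
\dot z=z^2+\lambda+\alpha(y),\qquad \dot y=v(y)+z\,\alpha'(y)+\varpi(z)\,k_\eps(y).
\end{equation}

\begin{prop}\label{planar}
The following holds whenever $\eps$ is small enough, a condition which is local in $\sigma$.
\begin{enumerate}[(i)]
\item The system (\ref{model}) is a gradient on $\{z>-\delta/2\}$. Its zeros lie in $\{|z|<\delta/2,\ |y|<r/2\}$, and the strip $|y|\le r/2$ is backward invariant. It is generalized Morse and has a framing, which is $(\partial_y,-\partial_z)$ outside a compact subset of $\{\zeta_1=1\}$.
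\item On every ray $z<\delta$. A ray which starts at a zero lies on a two-dimensional unstable stratum.
\item Let $\sigma_m\to\sigma$ and $\eps_m\to0$. On $\{z\le-\delta\}$ the system converges in $C^1$ to $(z^2+\lambda,v)$. If $(z_m,y_m)$ lies on a ray, $z_m\le-\delta$ and $y_m\to y$, then $\lambda(\sigma)=0$ and $(\sigma,y)\in\Lambda(v)$.
\end{enumerate}
\end{prop}

\begin{proof}
The first two sentences of (i) and the $C^1$ convergence in (iii) are read off from the formulas.

\medskip\noindent\emph{The zeros.} Outside the boxes and for $|y|\le r/2$ we have $\dot y=(1+\eps\zeta_1z)v$, and the zeros of $v$ are simple. So the zeros of the system have multiplicity at most two. In a core and for $z>-\delta/2$, dividing $z$ and $u$ by $\eps^3$ and rescaling time gives the system of Lemma \ref{cusp}. In the rest of a box, with $\bar u=u/\eps$ and $\bar\mu=\mu/\eps^2$, the equation $\dot u=0$ reads
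\[
\bar u^2+\bar\mu+\eps z\beta_0(\bar u,\bar\mu)=0.
\]
Here $|\bar u|\ge1/3$, and we can solve for $\bar u$ as a function of $\eps z$. Along this curve, $\dot z$ has second derivative $2+o(1)$ with respect to $z$. So the multiplicity is again at most two, and at a birth-death point orbits arrive from a direction close to $-\partial_z$.

In a box we always use the orientation given by $u$. There $v\le\beta$, so $\beta<0$ implies $\dot u\le(1+\eps z)\beta<0$. Hence there are two kinds of zeros. A \emph{coupled} zero lies in a box and has $\beta>0$, so its Jacobian is symmetric with positive off-diagonal entries. An \emph{uncoupled} zero lies on an invariant line $y=c$, where $c$ is a simple zero of $v$ and $\beta(c)=0$. Its Jacobian is diagonal, and the second entry has the sign of $v'(c)$.

\medskip\noindent\emph{The framing.} At each zero we use as many vectors from the following lists as are needed. Over a source of $v$ with framing $e$, an uncoupled zero gets $(e,-\partial_z)$. Over a sink it gets $-\partial_z$. Notice that $e=-\partial_u$ in a box. At a coupled zero, the eigenvectors of the larger and of the smaller eigenvalue are
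\[
p=-\sin\vartheta\,\partial_z-\cos\vartheta\,\partial_u,\qquad q=-\cos\vartheta\,\partial_z+\sin\vartheta\,\partial_u,\qquad 0<\vartheta<\pi/2 .
\]
We take $(p,sq)$, where $s$ is given by Lemma \ref{cusp} in the cores and is $1$ elsewhere. The direction at birth-death points is correct. Outside the cores we have just seen this, and for saddle-sources in a core it is part of Lemma \ref{cusp}. At a saddle-sink in a core $k_\eps$ vanishes, and the cubic term $-(z^3+u^3)/3$ of the potential is positive on $p$.

When coupled zeros tend to an uncoupled one, $\vartheta$ tends to $0$ if the $y$-eigenvalue is the larger one, and to $\pi/2$ if it is the smaller one. So our frames are continuous, except at the closed set of uncoupled sources whose $z$-eigenvalue is at least the $y$-eigenvalue. We multiply $\vartheta$ by a function which vanishes on this set and equals $1$ outside a neighborhood of it consisting of sources. This proves (i).

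\medskip\noindent\emph{The rays.} An uncoupled saddle-source has $z=0$ and $\lambda=-\alpha(c)=O(\eps)$, where $c$ is a source of $v$. Its ray is $\{z<0,\ y=c\}$, and (ii) and (iii) are clear.

Let $\gamma$ be the ray of a coupled saddle-source $(z_*,u_*)$, and orient the whole $y$-line by the coordinate $u$ of its box. Both diagonal entries of the Jacobian are positive. This gives $z_*>0$, and also $u_*>0$: the second entry is $2u$ in the core off $\supp k_\eps$, it is $2u+O(\eps^2)$ with $|u|\ge\eps/3$ outside the core, and $u>0$ on $\supp k_\eps$.

The ray is tangent to $q$, so $\dot z$ and $\dot u$ have opposite signs for large times. The velocity solves the linearized equation, whose off-diagonal entries $\alpha'$ and $\alpha'+\varpi'k_\eps$ are non-negative where $\beta\ge0$. Hence the opposite signs persist in backward time as long as $\beta\ge0$. There are two cases.

Suppose that $\dot z>0>\dot u$. In backward time $u$ increases, so $\beta$ stays positive inside the box. The ray cannot reach $u=2\eps$, where $\dot u>0$. So it stays in the box, and $z\le z_*$ on it. If it crosses $z=0$, then $\lambda+\alpha$ is positive there and negative at $u_*$, so $\lambda=O(\eps)$.

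Suppose that $\dot z<0<\dot u$. Let $u_1$ be the first zero of $\beta$ to the left of $u_*$. It exists because $\beta<0$ at the left end of $\{|y|\le r/2\}$. It cannot lie in a box of the opposite orientation, since $\beta<0$ at the right end of such a box. Therefore $v(u_1)\le\beta(u_1)=0$, and $\dot u\le0$ on the line $u=u_1$. So the ray never reaches this line, and the signs persist forever. On the ray we have $z>z_*>0$ and $z^2<-\lambda-\alpha$.

This proves (iii) and the bound in (ii). Suppose finally that $\gamma$ starts at a zero. If this zero is coupled, its one-dimensional unstable strata are tangent to $p$, whose components have equal signs, so $\gamma$ lies on none of them. If it is uncoupled, we are in the second case. The zero then lies on $u=u_1$, has $z>0$, and repels in the $u$-direction. So it is a source.
\end{proof}

\section{Modifying a family in a tube}\label{tubesec}

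Fix $1\le j<n$. In this section and the next, $X$ is a framed generalized Morse family without tangencies near $A$. We treat two cases together.
\begin{itemize}
\item \emph{Case I:} $X$ satisfies $(T_{j+1})$. The \emph{target strata} are the stable strata of codimension $j$ of the points of $\Gamma_j$.
\item \emph{Case II:} $X$ satisfies $(T_j')$. The \emph{target strata} are the stable strata of codimension $j$ of the points of $\Sigma^j\setminus\Sigma^{j+1}$.
\end{itemize}
Removing the tangencies from the target strata gives $(T_j')$ in Case I and $(T_j)$ in Case II.

Choose a smooth $\tau:B\to[0,1]$ which vanishes near $A$ and is such that there are no tangencies over the closure of $\{\tau<1\}$. After a small perturbation of $f$ near $\Sigma$, which is harmless by Corollary \ref{open}, $X$ is transverse to the zero section over $\{\tau\ge1/8\}$. Rescaling $f$ and the metric, we assume that $1/3<f<2/3$.

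In Case I, let $S=\Gamma_j\cap\{\tau\ge1/4\}$, and let $K$ be the union of the stable strata of codimension greater than $j$. In Case II, let $S'$ be an open neighborhood in $\Sigma^j\setminus\Sigma^{j+1}$ of the compact set of Corollary \ref{open}, and let $S\subset(\Sigma^j\setminus\Sigma^{j+1})\cap\{\tau\ge1/4\}$ be a compact neighborhood of $\overline{S'}$. Here $K$ is the union of the stable strata of codimension at least $j$ of the zeros outside $S'$. In both cases $K$ contains no tangency. By Lemma \ref{limits} and (\ref{count}), $K$ is compact and no non-constant orbit in $K$ starts in $S$.

\begin{lem}\label{chart}
After a change of the metric in an arbitrarily small neighborhood of $S$, which preserves the properties above, there are a manifold $C\supset S$ as in Section \ref{linesec} and fibrewise coordinates $(x,z,w,c)$ near $S$ in which $X$ is
\begin{equation}\label{nf}
\dot x=-x,\qquad \dot z=z^2+\lambda,\qquad \dot w=w,\qquad \dot c=v_0(c).
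\end{equation}
Here $c\in C$, $w\in\R^{j-1}$, $e_i=\partial_{w_i}$ for $i<j$, and $x$ ranges in a Euclidean bundle, trivialized along the leaves.

In Case I, $c=(\sigma,y)$, where $y$ ranges in an interval and $\sigma$ in a manifold $P$ that is mapped to $B$ by a local diffeomorphism. Moreover $\lambda=\lambda(\sigma)$, $v_0=y\,\partial_y$ and $(e_j,e_{j+1})=(\partial_y,-\partial_z)$. In Case II the variable $z$ is absent and $e_j$ frames $v_0$.
\end{lem}

\begin{proof}
Along $S$, let $F$ be the sum of the stable space and the span of $e_1,\dots,e_j$ in Case I, or of $e_1,\dots,e_{j-1}$ in Case II. Extend $F$ to a vertical subbundle near $S$. The Hessian is non-degenerate on $F$, so $C_0=\{df|_F=0\}$ is a submanifold which meets the fibres in arcs. By the Morse lemma with parameters, in suitable tubular coordinates $f$ is the sum of $f|_{C_0}$ and the standard quadratic form on $F$. In Case II we take $C=C_0$. In Case I we apply the Morse lemma once more, to the derivative of $-f|_{C_0}$ along the arcs, oriented by $-e_{j+1}$, and write this derivative as $z^2+\lambda$. We then take $P=\{z=0\}\subset C_0$.

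In both cases (\ref{nf}) is the negative gradient of $f$ for some metric. We interpolate between the inverses of this metric and of the old one, using cut-off functions $\theta_m$ which equal $1$ near $S$, have supports shrinking to $S$, and satisfy $|d\theta_m|\dist(\cdot,\Sigma)\to0$. Functions of the logarithm of a smoothed distance from $S$ have these properties. Since $|df|=O(\dist(\cdot,\Sigma))$ along the fibres, the resulting gradients converge tamely to $X$. Lemma \ref{limits} and Corollary \ref{open} apply.
\end{proof}

In Case II, $y$ denotes a local coordinate on the leaves, and $z$ is to be read as $0$. The \emph{height} $h(c)$ is $f(c)$ in Case II, and is the value of $f$ at $\sigma\in P$ in Case I. We set $R=(|x|^2+z^2)^{1/2}$ and consider the tube
\[
T=\{R\le4\rho,\ |w|\le4\rho,\ \dist(c,S)\le\rho^3\}.
\]
Its \emph{wall} is the part where $R=4\rho$ and $z\le\rho$.

\begin{lem}\label{constants}
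There are numbers $1/10>g\gg\rho\gg\delta>0$ with the following properties.
\begin{enumerate}[(a)]
\item An orbit in $K$ which meets $T$ stays from then on in the chart, with $w=0$ and with $z$ and $c$ constant.
\item Let $X'$ be $C^0$-close to $X$ and equal to $X$ outside $T$. Then a backward orbit, or broken orbit, of $X'$ issuing from a point of the wall of height $h$ returns to $T$ only at heights at least $h+g$.
\item In Case I, consider a point of the wall with $|z|\le2\delta$, $|w|\le\delta$ and $\dist(c,S)\le\delta$. Its backward orbit never returns to $T$, and at this point $N^u$ contains no $\xi\ne0$ whose $x$-component satisfies $|\xi_x|\le\delta|\xi|$.
\end{enumerate}
\end{lem}

\begin{proof}
If orbits in $K$ passed arbitrarily close to $S$ and then left the chart, a limit would give a non-constant orbit in $K$ starting in $S$. This and (\ref{nf}) prove (a).

In backward time $R$ increases along an orbit issuing from the wall. So the orbit reaches a distance from $S$ which is independent of $\rho$ before it can return to $T$. Meanwhile $f$ grows by a definite amount, say $3g$. Afterwards $f$ cannot drop by $g$, because every interval of length $g$ contains a level on which $|\nabla f|$ is uniformly positive, and $X'$ crosses this level in the same direction as $X$. For small $\rho$ we have $|f-h|<g/2$ on $T$, and (b) follows.

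As $\delta\to0$, the points in (c) accumulate on strong stable manifolds of points of $S$. These lie in $K$ and have conormal space $\{\xi_x=0\}$. So (c) follows from (a), the compactness of $K$ and Lemma \ref{limits} (iii).
\end{proof}

Let $r\ll\delta^3$. We choose an open set $N\subset C$ and a cut-off function $\zeta$ on $C$ which equals $1$ near $\overline N$ and is supported within distance $O(r)$ from $S$. In Case II we require $N\cap\Sigma^j=S'$. In Case I we take
\[
N=\{\tau>h+g/2,\ |\lambda|<r,\ |y|<r/2\},
\]
and $\zeta=\zeta_1\zeta_2$ as in Section \ref{planesec}, supported in $\{\tau>h\}$. Let $\chi_1,\chi_2$ be cut-off functions of $R$ and $|w|$. The function $\chi_1$ is $1$ where $\max(R,|w|)\le\rho$ and $0$ where this maximum is at least $3\rho/2$. For $\chi_2$ the corresponding values are $3\rho$ and $7\rho/2$.

The modification depends on the following \emph{data}:
\begin{itemize}
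\item a framed field $v$ on $C$ with $|v-v_0|<r$, equal to $v_0$ outside a compact subset of $N$, and normal in Case I;
\item a field $\Psi=(\Psi_w,\Psi_c)$ with $|\Psi|<r$, which depends on $x$ only through $|x|$ and has compact support in $\{2\rho<R<3\rho,\ |w|<\rho,\ c\in N\}$;
\item in Case I, a positive function $\eps<r$ for which Proposition \ref{planar} holds.
\end{itemize}
In Case I, let $V$ be the right-hand side of the second equation in (\ref{model}). In Case II, let $V=v$. The modified family $X'$ is
\begin{equation}\label{modified}
\begin{aligned}
\dot x&=-x, &\qquad \dot z&=z^2+\lambda+\chi_1\alpha,\\
\dot w&=w+\Psi_w, &\qquad \dot c&=\bigl(1-\chi_1-\zeta(\chi_2-\chi_1)\bigr)v_0+\chi_1V+\Psi_c .
\end{aligned}
\end{equation}
It equals $X$ outside $T$ and is $O(r)$-close to $X$. Where $\chi_1=1$, it is the product of a linear system with (\ref{model}) or with $v$. So for small $r$, Lemma \ref{isgrad} shows that $X'$ is a framed generalized Morse gradient family. The open cover in that lemma can be chosen in terms of $\rho$ and $\delta$ only.

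\begin{lem}\label{keep}
For any data, $X'$ satisfies $(T_{j+1})$ in Case I and $(T_j')$ in Case II. A tangency on a target stratum of $X'$ can only end at a zero in the tube with $c\in N$. In Case I, such a tangency meets $\{R=\rho\}$, and does so for the last time at a point with $z<-\delta$.
\end{lem}

\begin{proof}
Consider an orbit in $K$. By Lemma \ref{constants} (a), it either avoids $T$, or enters it once along the $x$-disk over a zero. If it avoids $T$, or if $X'=X$ along this disk and near its center, then it keeps its stable and unstable strata and remains transverse. In Case II this applies to all orbits in $K$, and proves the lemma.

In Case I, let $\gamma$ end at a source or saddle-source of (\ref{model}), with $\sigma\in\supp\zeta_1$. Follow $\gamma$ backward. As long as $R\le\rho$ we have $w=0$, and $(z,y)$ is constant or moves on a ray. If $\gamma$ never reaches $R=\rho$, then $x=0$ and $\gamma$ is a planar connection. By Proposition \ref{planar} (ii), its unstable stratum contains all the directions $z,y,w$, so $\gamma$ is transverse.

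Suppose that $\gamma$ reaches $R=\rho$ with $z\ge-\delta$. Then $|z|\le\delta$ there, and within time $2$ the orbit reaches a point of the wall as in Lemma \ref{constants} (c). Up to this point its stable stratum is invariant under orthogonal transformations of $x$. So the $x$-component of any $\xi\in N^s$ is radial, and $\xi(X')=0$ gives
\[
|\xi_x|\,|x|\le\bigl(4\delta^2+O(r)\bigr)|\xi| .
\]
Hence $|\xi_x|\le\delta|\xi|$, and $\gamma$ is transverse. This covers all strata of codimension $j+1$ and proves the last claim.

A saddle-source with $c\notin N$ is a point of the original $\Gamma_j$ with $\tau\le h+g/2<1$. In the tube its stable set is still $\{w=y=0,\ z\le0\}$. By Lemma \ref{constants} (b), its past meets $T$ only at heights greater than $\tau$, where $X'=X$. So it has no tangency. Over $\{\tau\le1/3\}$ nothing has been changed at all.
\end{proof}

\section{Removing the tangencies}\label{removesec}

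Let $C_*=\overline N\cap\{\lambda=0\}$ in Case I, and $C_*=\overline N$ in Case II. For $c\in C_*$, let $D_c$ be the set of points over $c$ with
\[
R=2\rho,\qquad z\le0,\qquad w=0.
\]
Near $D_c$ we have $\dot c=0$. So the orbits through $D_c$ sweep out a manifold of codimension $j$, whose conormal space along $D_c$ is spanned by $dw$ and $dy$. We call $c$ \emph{regular} if this manifold is transverse to all unstable strata of $X'$ along $D_c$. By Lemma \ref{constants} (b), regularity depends only on $\Psi$ between $D_c$ and the wall, and on the data at heights at least $h(c)+g$.

\begin{defn}
The data are good above $t$ if the following conditions hold.
\begin{enumerate}[(1)]
\item Every point of $\Lambda(v)\cap C_*$ of height at least $t$ is regular.
\item In Case I, for every $\sigma$ of height at least $t$, the target strata of the zeros over $\sigma$ have no tangency, and this remains true if $\eps(\sigma)$ is replaced by any smaller positive number.
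\end{enumerate}
\end{defn}

In Case II, the manifold swept out by $D_c$ for $c\in\Lambda(v)$ is the target stratum of $c$, with the zero removed. So in both cases our aim is to find data which are good above $0$.

\begin{lem}\label{sard}
Assume that the data are good above $t$. Let $Z$ be the set of points of $C_*\cap\{h\ge t-g/2\}$ which are not regular. Then $Z$ is compact, and is upper semicontinuous under fibrewise $C^1$-small changes of $\Psi$. Given a compact set $L\subset N\cap\{h<t\}$ and $\eta>0$, an arbitrarily small such change, supported in $\{h<t\}$, achieves that $Z\cap L$ contains no arc of a leaf of length $\eta$.
\end{lem}

\begin{proof}
Let $c$ be regular with $h(c)\ge t-g/2$, and consider a broken orbit whose last piece meets $D_c$. By (\ref{count}), this piece starts in $\Sigma^{j+1}$. If it starts in $T$, it does so at a height greater than $t$. By Lemma \ref{keep} and condition (2), no tangency ends at its starting point. Repeating the argument, we see that no earlier piece is a tangency. Lemma \ref{limits} (iii) then gives:
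\begin{equation}\label{closed}
\text{at points of $D_c$, limits of covectors in $N^u$ belong to $N^u$.}
\end{equation}
This remains valid when the vector field varies in $C^1$. So regularity is open in $(c,\Psi)$, which proves the first claim.

Choose finitely many small compact product sets $B'\times J\subset N\cap\{h<t\}$, with $B'\subset B$ and $J$ an arc, such that each arc of length $\eta$ in $L$ contains some $\{b\}\times J$. By semicontinuity we can treat them one at a time. So it is enough to arrange that no $\{b\}\times J$ is contained in $Z$.

Pick distinct interior points $y_0,\dots,y_d$ of $J$. Choose a thin shell $\{R_1<R<R_2\}$, with $R_1>2\rho$, such that $\Psi$ vanishes for $R\le R_2$. For a small vector $a\in\R^j$, add to $\Psi$ the constant field $a$ in the variables $(w,y)$, multiplied by a bump function of $R$ supported in this shell, and cut off outside a small neighborhood of $\{w=0,\ y=y_i\}$. In crossing the shell, the backward orbits of $D_{(b,y_i)}$ are displaced in $(w,y)$ by an invertible linear function of $a$. The unstable strata they meet beyond the shell do not depend on $a$, by Lemma \ref{constants} (b). By the parametric transversality theorem, $(b,y_i)\notin Z$ for almost every small $a$. The same $a$ then works for all nearby $b$.

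We obtain an open cover of $B'$, and on each of its members a suitable small vector for each $i$. Since $\dim B=d$, this cover has a finite refinement by compact sets which fall into $d+1$ families, each consisting of disjoint sets. Over the sets of the $i$-th family we use the corresponding vectors at $y_i$, and cut them off nearby. The changes at different $y_i$ do not interfere. Now every $b\in B'$ has some $i$ with $(b,y_i)\notin Z$.
\end{proof}

\begin{prop}\label{step}
There are data which are good above $0$. The corresponding family $X'$ satisfies $(T_j')$ in Case I and $(T_j)$ in Case II.
\end{prop}

\begin{proof}
The data $v=v_0$ and $\Psi=0$, with a small $\eps$, are good above $1$. We assume that the data are good above $t$, and make them good above $t-g/2$.

Let $Z$ be as in Lemma \ref{sard}. The points of $\Lambda(v)\cap C_*$ on the boundary of $N$ are regular by Lemma \ref{keep}. Hence $\Lambda(v)\cap Z$ has a compact neighborhood $L\subset N\cap\{h<t\}$. Lemma \ref{avoid} provides $\eta$ and $Z^+$. By Lemma \ref{sard} we change $\Psi$ so that the new set $Z'$ lies in $Z^+$ and $Z'\cap L$ contains no arc of length $\eta$. We then change $v$ by Lemma \ref{avoid}, so that $\Lambda(v)\cap Z'=\emptyset$. In Case I we also make $v$ normal again. These changes take place at heights less than $t$, and are small enough to preserve the bounds in the definition of the data. The set $Z'$ does not depend on $v$ and $\eps$ at heights less than $t+g/2$. So (1) holds above $t-g/2$, and Case II is settled.

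In Case I we decrease $\eps$ on $\{h<t+g/2\}$, making it very small on $\{h\le t+g/4\}$. This keeps Proposition \ref{planar} valid, and preserves (2) above $t$. We claim that (2) also holds for $t-g/2\le h\le t$ once $\eps$ is small enough.

If not, there are $\sigma_m\to\sigma$ in this range, numbers $\eps_m\to0$, and tangencies $\gamma_m$ on target strata over $\sigma_m$. By Lemma \ref{keep}, $\gamma_m$ crosses $R=\rho$ at a point with $w=0$, with $z_m<-\delta$, and with $(z_m,y_m)$ on a ray. By Proposition \ref{planar} (iii), we may assume that $(\sigma_m,y_m)$ converges to some $c\in\Lambda(v)\cap C_*$. By (1), $c$ is regular.

At the crossing point, $N^s$ is spanned by $dw$ and $\dot z\,dy-\dot y\,dz$. Here $\dot y\to0$, while $\dot z$ stays bounded away from zero. So $N^s$ converges to the span of $dw$ and $dy$. On $\{z\le-\delta,\ R\le2\rho\}$ the fields (\ref{modified}) converge in $C^1$, and near $w=0$ the limit satisfies $\dot y=\chi_1v$. It therefore leaves invariant the set where $w=0$ and $(\sigma,y)=c$. It follows that $\gamma_m$ crosses $R=2\rho$ at points converging to $D_c$, and that $N^s$ converges to the span of $dw$ and $dy$ there too. At these points $N^u$ does not depend on $\eps_m$. By (\ref{closed}), unit covectors in $N^s\cap N^u$ subconverge to an element of $N^u$ in the span of $dw$ and $dy$. This contradicts the regularity of $c$.

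After finitely many steps the data are good above $0$. The last claim follows from Lemma \ref{keep}.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Let $\kappa>0$, and let $U'$ be an open neighborhood of the zero set, with closure in $U$, on which $|X|<\kappa$. Let $U''$ be a smaller one, with closure in $U'$. We apply Theorem \ref{EMthm} to $f$, to the foliation by fibres, and to the closed set $\pi^{-1}(A)\cup(E\setminus U'')$. As in Lemma \ref{EM1}, we multiply the new gradient by a positive function, which amounts to a change of metric. We obtain a framed generalized Morse family which agrees with $X$ near $\pi^{-1}(A)$ and outside $U'$, and which is $2\kappa$-close to $X$.

This family satisfies $(T_n)$. For $j=n-1,\dots,1$, Proposition \ref{step} leads first from $(T_{j+1})$ to $(T_j')$, and then from $(T_j')$ to $(T_j)$. Each of these finitely many steps produces a framed generalized Morse family and changes nothing over a neighborhood of $A$. Each can be made arbitrarily $C^0$-small, with support in $U$. The last family satisfies $(T_1)$, so it has no tangencies.
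\end{proof}

\begin{proof}[Proof of the Corollary]
Take a family given by Theorem \ref{main1}. By multijet transversality and Corollary \ref{open}, after a small perturbation its birth-death points are generically unfolded and project to an immersed hypersurface $\Delta$ with normal crossings. For $b\notin\Delta$ the field $X_b$ is Morse-Smale, so its unstable manifolds form a CW-decomposition by \cite[Theorem 1]{AM}. By structural stability \cite{PS}, this decomposition is locally constant up to homeomorphism. Over a smooth point of $\Delta$ there is exactly one birth-death point and no tangency.
\end{proof}

\begin{thebibliography}{HW}
\bibitem[AM]{AM} A.~Abbondandolo and P.~Majer, \emph{Stable foliations and CW-structure induced by a Morse-Smale gradient-like flow}, arXiv:2003.07134.
\bibitem[BG]{BG} J.-M.~Bismut and S.~Goette, \emph{Families torsion and Morse functions}, Ast\'erisque \textbf{275} (2001).
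\bibitem[Ce]{Ce} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970).
\bibitem[Co]{Co} C.~Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conference Series 38, Amer. Math. Soc., 1978.
\bibitem[DP]{DP} M.~J.~Dias Carneiro and J.~Palis, \emph{Bifurcations and global stability of families of gradients}, Publ. Math. IH\'ES \textbf{70} (1989), 103--168.
\bibitem[EM]{EM} Y.~M.~Eliashberg and N.~M.~Mishachev, \emph{The space of framed functions is contractible}, Essays in Mathematics and its Applications, Springer, 2012; arXiv:1108.1000.
\bibitem[FP]{FP} A.~Fathi and P.~Pageault, \emph{Smoothing Lyapunov functions}, Trans. Amer. Math. Soc. \textbf{371} (2019).
\bibitem[Fl]{Fl} G.~Fleitas, \emph{Replacing tangencies by saddle-nodes}, Bol. Soc. Brasil. Mat. \textbf{8} (1977).
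\bibitem[FO]{FO} G.~Fusco and W.~M.~Oliva, \emph{Jacobi matrices and transversality}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{109} (1988).
\bibitem[HW]{HW} A.~Hatcher and J.~Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque \textbf{6} (1973).
\bibitem[Ig1]{Ig1} K.~Igusa, \emph{Higher singularities of smooth functions are unnecessary}, Ann. of Math. \textbf{119} (1984).
\bibitem[Ig2]{Ig2} K.~Igusa, \emph{The space of framed functions}, Trans. Amer. Math. Soc. \textbf{301} (1987).
\bibitem[Lu]{Lu} J.~Lurie, \emph{On the classification of topological field theories}, Current Developments in Mathematics 2008, International Press, 2009.
\bibitem[Ma]{Ma} R.~Ma\~n\'e, \emph{Characterizations of AS diffeomorphisms}, Lecture Notes in Math. 597, Springer, 1977.
\bibitem[Ne]{Ne} S.~Newhouse, \emph{On simple arcs between structurally stable flows}, Lecture Notes in Math. 468, Springer, 1975.
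\bibitem[NP]{NP} S.~Newhouse and M.~M.~Peixoto, \emph{There is a simple arc joining any two Morse-Smale flows}, Ast\'erisque \textbf{31} (1976), 15--41.
\bibitem[PS]{PS} J.~Palis and S.~Smale, \emph{Structural stability theorems}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970.
\bibitem[PT]{PT} J.~Palis and F.~Takens, \emph{Stability of parametrized families of gradient vector fields}, Ann. of Math. \textbf{118} (1983).
\bibitem[Sm]{Sm} S.~Smale, \emph{On gradient dynamical systems}, Ann. of Math. \textbf{74} (1961).
\bibitem[Ta]{Ta} F.~Takens, \emph{Moduli of stability for gradients}, Singularities and Dynamical Systems, North-Holland, 1985.
\end{thebibliography}

\end{document}
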